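# Positive equations with two catalytic variables, non-D-finite series, and a universal logarithm

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F(t,u,v)$ be defined by a non-linear equation
$$F=P_0(u,v)+t\,Q(F,\Delta_uF,\Delta_vF,\Delta_u\Delta_vF,t,u,v),$$
where $\Delta_u,\Delta_v$ are divided differences and $P_0,Q$ are polynomials with non-negative coefficients. Under irreducibility and aperiodicity conditions, we prove that
$$[t^nu^iv^j]F\sim c_{i,j}\,\rho^{-n}\,n^{-3}(\log n)^{-2},$$
so that $F$ is neither algebraic nor D-finite. The only possible exception is when a random walk attached to the equation has finite variance and correlation at most $-1/\sqrt2$. This exception is often excluded by inspection, and we show that it does occur. One application counts pairs of Tamari intervals with a common maximum.

## 1. Introduction

Consider plane trees whose vertices carry labels in $\mathbb N^2$. A leaf has label $(0,0)$. The label of a binary vertex is the sum of those of its children and of a vector of $\{0,1\}^2$. The label of a unary vertex is that of its child, minus $(1,0)$ or $(0,1)$. Let $t$ count inner vertices, and let $u,v$ record the label of the root. Then
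$$F=1+t(1+u)(1+v)F^2+t\Delta_uF+t\Delta_vF, \tag{1}$$
where
$$\Delta_uF=\frac{F(u,v)-F(0,v)}u,\qquad \Delta_vF=\frac{F(u,v)-F(u,0)}v .$$
With labels in $\mathbb N$, the analogous series is algebraic, by the theorem of Bousquet-Mélou and Jehanne [7]. With $F$ in place of $F^2$, Equation (1) would count walks in a quadrant. As it stands, it is covered by neither theory.

This paper deals with the general equation of this kind,
$$F=P_0(u,v)+t\,Q\big(F,\Delta_uF,\Delta_vF,\Delta_u\Delta_vF,t,u,v\big), \tag{2}$$
where $P_0$ and $Q$ are polynomials with non-negative real coefficients. We determine the asymptotic behaviour of its solution without solving it. Positive non-linear equations give the factor $n^{-3/2}$ with no catalytic variable, and $n^{-5/2}$ with one. We show that the next term of this sequence is $n^{-3}(\log n)^{-2}$.

### 1.1. Some history

Equations with one catalytic variable go back to Temperley, Tutte and Brown. Their solutions are algebraic [7]. This remains true for several variables when the unknown series depend on nested sets of variables [20].

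For positive non-linear equations with one catalytic variable, the exponent $5/2$ was established by Drmota, Noy and Yu at order one [14]. Drmota and Hainzl treated order two under an extra condition [13], and Contat and Curien treated every order [10]. Banderier and Drmota have dealt with linear systems [3].

With two independent variables, the general theory concerns *linear* equations, mostly those of quadrant walks [8, 15]. There the exponent is not universal. Excursions have a factor $n^{-1-\pi/\arccos(-r)}$, where $r$ is a correlation [12], and this often rules out D-finiteness [5].

Non-linear equations have been studied one at a time. Those of coloured maps can be solved thanks to their special structure [4]. Defant, Elvey Price and Guttmann met an instance of (2) in stack sorting, noted that it escapes the systematic methods, and conjectured a logarithmic singularity from numerical data [11]. The factor $n^{-3}(\log n)^{-2}$ was found by Bousquet-Mélou and Courtiel in an exactly solved model of forested maps [6]. We know of no earlier general result on the asymptotics of (2).

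### 1.2. Contents

***A critical random walk.*** Section 2 attaches a random walk on $\mathbb Z^2$ to (2). The idea that such a walk governs a catalytic equation is central in [10].

***A universality theorem.*** Section 3 states the main result and applies it to a large family of equations containing (1), and to Tamari lattices.

***The discriminant.*** As in [7], a discriminant vanishes doubly wherever the kernel vanishes. We prove in Section 4 that, outside the exceptional case, it is asymptotic to the cube of a linear form.

***From two variables to one.*** The zeros of the kernel now form a curve. In Section 5 we glue the two catalytic planes along this curve, and obtain a single local coordinate. Conformal gluing is classical for quadrant walks [15]. Here the curve depends on the unknown series, and degenerates at the singularity. The pair of folds that controls it is the configuration studied by Melrose in another context [18].

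***The singularity.*** In the new coordinate, the linearized equation is solved by a Cauchy integral (Section 6). Section 7 applies this to the first four derivatives of $F$.

Section 8 shows that the exception is real, and Section 9 lists open questions.

### 1.3. Notation

For $p=(i,j)$, we write $F_p(t)=[u^iv^j]F$. Inequalities between series hold coefficient by coefficient. Dots, and exponents in parentheses, denote derivatives in $t$. We write $a\lesssim b$ for $a=O(b)$, and $a\asymp b$ when also $b\lesssim a$. The letter $\delta$ denotes small positive constants.

## 2. The kernel and its critical point

Let $S_0,\dots,S_3$ be the derivatives of $tQ$ in its first four arguments, evaluated at the solution. Put
$$\mathcal LG=S_0G+S_1\Delta_uG+S_2\Delta_vG+S_3\Delta_u\Delta_vG,\qquad S=S_0+\frac{S_1}u+\frac{S_2}v+\frac{S_3}{uv}.$$
The exponents of $(u,v)$ in $S$ are called *steps*. Draw an arrow from $(i,j)$ to $(i',j')$ if $u^{i'}v^{j'}$ occurs in $\mathcal L(u^iv^j)$. This means that $F_{i,j}$ appears in the equation for $F_{i',j'}$. We call (2) *admissible* if it is

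- *non-linear*: $Q$ has total degree at least 2 in its first four arguments;
- *irreducible*: $F_{1,1}\ne0$, and every point of $\mathbb N^2$ can be reached from $(1,1)$;
- *aperiodic*: the exponents of $(t,u,v)$ in $S$ generate the group $\mathbb Z^3$.

We assume this throughout.

A path can be translated by any vector of $\mathbb N^2$. Hence all points with positive coordinates communicate, and the steps generate $\mathbb Z^2$ as a semigroup. In particular $S_1+S_3$ and $S_2+S_3$ are non-zero. Every monomial of $\mathcal LF$ occurs in $F$, so no $F_p$ is constant. Since $t\dot F\ge\mathcal L(t\dot F)$, a path from $p$ to $p'$ gives, for some $k$,
$$n\,[t^n]F_{p'}\gtrsim (n-k)\,[t^{n-k}]F_p. \tag{3}$$
Thus the $F_{i,j}$ with $i,j\ge1$ have a common radius of convergence $\rho$. It is positive, by domination at $u=v=1$.

Write
$$F=f+uA(u)+vB(v)+uv\,z(u,v).$$
By non-linearity, $S$ dominates the product of $z$ by a positive monomial. For $G=c+ua(u)+vb(v)+uvZ$, we have
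$$G-\mathcal LG=K_f\,c+K_A\,a+K_B\,b+K\,Z, \tag{4}$$
with
$$K_f=1-S_0,\quad K_A=u-uS_0-S_1,\quad K_B=v-vS_0-S_2,\quad K=uv(1-S).$$
We call $K$ the *kernel*.

**Proposition 1.**

(a) *If $S\le1$ at a positive point $(t,u,v)$, then $F$ converges there. If $S<1$, it converges in a neighbourhood.*

(b) *The radius $\rho$ is finite. There is a unique positive pair $(u_c,v_c)$ with $S(\rho,u_c,v_c)\le1$, and equality holds.*

(c) *Each $F_p$ is analytic at every point $t\neq\rho$ of the disc $|t|\le\rho$.*

**Proof.** (a) Since $S$ is finite, so is $z$. At our point, $K\ge0$ and $K_f,K_A,K_B>0$. Every truncation $G$ of $F$ in powers of $t$ satisfies $G\le P_0+tQ(0,0,0,0,t,u,v)+\mathcal LG$. So (4) bounds $f,A,B$.

If $S<1$, then $\mathcal L$ has norm less than 1 on the algebra of series converging absolutely at $(u,v)$. By the implicit function theorem in this algebra, $s\mapsto F(st,su,sv)$ is analytic at $s=1$. Pringsheim's theorem concludes.

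(b) In logarithmic coordinates, the sets $O_t=\{S(t,\cdot)\le1\}$ are compact and convex. They decrease with $t$, and are empty for large $t$.

Suppose $O_t$ is empty. By compactness, some finite truncation of $S(t,\cdot)$ has a minimum greater than 1. Normalized at this minimum, it defines a centred walk on $\mathbb Z^2$, which is recurrent. Hence $[u^0v^0]S^n>1$ for some $n$. For $p$ far from the axes we have $\dot F_p\ge\dot F_p\,[u^0v^0]S^n$, so that $\dot F_p(t)=\infty$ and $t\ge\rho$.

It follows that $\rho<\infty$, and that $O_\rho=\bigcap_{t<\rho}O_t$ is non-empty. By (a), $S(\rho,\cdot)$ is nowhere less than 1. Strict convexity gives uniqueness.

(c) Rescale so that $\rho=u_c=v_c=1$, and take $|t|=1$, $t\ne1$. By aperiodicity, there are two paths from $(1,1)$ with the same end, whose exponents of $t$ differ by 1. Their translates produce a uniform cancellation in $((1+\mathcal L)/2)^n(u^iv^j)$, for a fixed large $n$ and all $i,j\ge1$. If $ij=0$, a fixed amount of mass is lost at the first step. So $((1+\mathcal L)/2)^n$ has norm less than 1. Hence $1-\mathcal L$ is invertible, and the implicit function theorem applies. ∎

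The *critical step* is the random vector $(X,Y)$, with coordinates at least $-1$, defined by
$$\mathbb E\,[u^Xv^Y]=S(\rho,u_cu,v_cv).$$

## 3. A universality theorem, and first examples

**Theorem 2.** *Let (2) be admissible. Its critical step is centred, and one of the following holds.*

(i) *The critical step has infinite variance. For every $p\in\mathbb N^2$, there is $c_p>0$ such that*
$$[t^n]F_p\sim c_p\,\frac{\rho^{-n}}{n^3(\log n)^2}.$$
*None of the series $F_p$ is D-finite, and neither is $F$.*

(ii) *The critical step has finite variance, and the correlation of $X$ and $Y$ is at most $-1/\sqrt2$.*

The proof occupies Sections 4 to 7. The law of $(X,Y)$ involves the unknown series, but the shape of the equation often suffices to exclude (ii).

### 3.1. Equations that are linear in the divided differences

**Corollary 3.** *Conclusion (i) holds for every admissible equation of the form*
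$$F=P_0+tQ_0(F,t,u,v)+tQ_1(t,u)\,\Delta_uF+tQ_2(t,v)\,\Delta_vF+tQ_3(t)\,\Delta_u\Delta_vF,$$
*and in particular for (1).*

**Proof.** Every step satisfies $XY\ge0$. ∎

### 3.2. Tamari intervals with a common maximum

A *flow* on a plane forest gives each vertex an integer at least $-1$, so that the sum over the descendants of any vertex, itself included, is non-negative. It is *closed* if the total is zero. Chapoton, Châtel and Pons proved that, under a bijection between forests and binary trees $T$, the number of closed flows is the number of elements $T'\le T$ of the Tamari lattice [9, Section 4].

**Corollary 4.** *The number of triples $(T_1,T_2,T)$ in the Tamari lattice of size $n$ with $T_1\le T$ and $T_2\le T$ is asymptotic to $c\,\gamma^nn^{-3}(\log n)^{-2}$, for some $c,\gamma>0$. This sequence, which begins $1,5,43,488$, is not P-recursive.*

**Proof.** Trees carrying two flows are counted by $z=\Delta_u\Delta_vF$, where
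$$F=\frac t{(1-u)(1-v)(1-z)}.$$
Our number is $[t^{n+1}]F_{0,0}$. The equation is admissible, except that $Q$ is a power series.

The proof of Theorem 2 uses polynomiality for two purposes only. The first is $\rho>0$, which here follows by domination at $u=v=1/2$. The second is that $F$ converges, and $Q$ is analytic, wherever $S\le1$. This holds because $S<\infty$ forces $u,v,z<1$.

By symmetry, $u_c=v_c$. Given the underlying trees, the two flows are independent and have the same weights. So $(X,Y)$ is a mixture of pairs of independent, identically distributed variables. Its covariance, if it exists, is non-negative. ∎

## 4. From convexity to a cube: the discriminant

From now on we rescale so that $\rho=u_c=v_c=1$. We put $u=e^{-x}$, $v=e^{-y}$, and regard $A$, $B$ as functions of $x$, $y$.

Write (2), right side minus left side, as $H(z,A,B,f,t,x,y)=0$. Along the solution, the first four derivatives of $H$ are $-K,-K_A,-K_B,-K_f$. The *critical point* is the value of all these variables at $t=u=v=1$. There, $H_z=0$ and $H_{zz}>0$. Hence, nearby,
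$$H=\zeta^2-\Phi(A,B,f,t,x,y),\qquad \zeta=(S-1)\,E(S,A,B,f,t,x,y),$$
where $\Phi$ and $E$ are holomorphic and $E$ has critical value $E_0>0$. The function $\Phi$ plays the role of the discriminant of $H$ in $z$. The equation becomes
$$D(t,x,y):=\Phi(A(x),B(y),f,t,x,y)=\zeta^2. \tag{5}$$
Where $\zeta=0$, we have $(\Phi_A,\Phi_B,\Phi_f)=(K_A,K_B,K_f)$. These are positive at the critical point.

**Lemma 5.** *Near the critical point, $A$, $B$ and $D$ have three derivatives in $(x,y)$, which are continuous in $(t,x,y)$ for $|t|\le1$, $\Re x\ge0$, $\Re y\ge0$. Moreover $D(1,x,0)=O(x^3)$ and $D(1,0,y)=O(y^3)$.*

**Proof.** Take $t<1$ real and $y=0$. By Proposition 1, the set where $S\le1$ is an interval $[x_-,x_+]$ with $x_-<0<x_+$. We have $S=1$ at both ends, $F$ is analytic on $(x_-,\infty)$, and $x_\pm\to0$ as $t\to1$.

We first check that (5) applies on the whole interval. There, $z$ and $A$ exceed their values at $x_+$, which tend to the critical ones. As long as $(z,A)$ stays in a fixed small neighbourhood, the inequality $S\le1$ keeps $z$ within $o(1)$ of its critical value. Then $H=0$ and $H_A\ne0$ do the same for $A$. By continuity, $(z,A)$ never leaves the neighbourhood.

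Up to a positive unit, $\Phi$ equals $A-\mathfrak a(B,f,t,x,y)$, with $\mathfrak a$ holomorphic. By (5), the function $\Psi(x)=A(x)-\mathfrak a$ vanishes at $x_-$, vanishes doubly at $x_+$, and satisfies $\Psi''(x_+)\ge0$. Rolle's theorem gives $x_2\in(x_-,x_+)$ with $\Psi''(x_2)=0$. Hence $\Psi'''(x_3)\ge0$ for some $x_3\in(x_2,x_+)$.

As $A$ has non-negative coefficients, both $A''$ and $-A'''$ decrease with $x$. Therefore
$$-A'''(x_+)\le-A'''(x_3)=O(1),\qquad 0\le\Psi''(x_+)\le\Psi''(x_2)+o(1)=o(1).$$
Let $t\to1$. By Fatou's lemma, $A'''(0)$ is finite at $t=1$, and then $\Psi=\Psi'=\Psi''=0$ there. The same holds for $B$. Dominated convergence gives the continuity. ∎

Put $\psi(x,y)=\mathbb E\,e^{-xX-yY}-1$, which is non-negative for $x,y\ge0$. Lemma 5 gives $\psi(x,0)=O(x^{3/2})$, and similarly in $y$. So *the critical step is centred*. By convexity, $\psi=O((x+y)^{3/2})$. Hence
$$D(1,x,y)=C(x,y)+o(|x|^3+|y|^3),$$
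where $C$ is a homogeneous cubic.

**Proposition 6.** *We have $C=(c_1x+c_2y)^3$ with $c_1,c_2\ge0$. If $c_1c_2=0$, the critical step has finite variance.*

**Proof.** By Vitali's theorem, $s^{-3/2}E_0\,\psi(sx,sy)$ converges to $\psi_0=\sqrt C$ in the open quadrant as $s\to0$, with all its derivatives. Along any real direction, Laplace transforms satisfy
$$\psi''\ge0,\qquad\psi''''\ge0,\qquad(\psi''')^2\le\psi''\psi'''',$$
and so does $\psi_0$. If $C\ne0$, choose a point where $\psi_0>0$ and a direction in which $\psi_0'=0$. Then $0=C''''=2\psi_0\psi_0''''+6(\psi_0'')^2$, so that $\psi_0''=\psi_0'''=0$. Thus $C$ is a non-zero constant along a line, and is therefore the cube of a linear form.

Suppose $c_1c_2=0$. The function $D_{xy}$ involves only $A,A',B,B'$, so it has two continuous derivatives. At $t=1$ it is thus $O(x^2+y^2)$, and
$$D(1,x,y)=D(1,x,0)+D(1,0,y)+O\big(xy(x^2+y^2)\big). \tag{6}$$
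For small $s>0$, choose $x,y>0$ with $\psi(x,0)=\psi(0,y)=s$. Both are $O(\sqrt s)$, and $xy=o(s)$ if one of the variances is infinite. In that case (6) gives $\psi(x,y)\sim\sqrt2\,s$. But since $X,Y\ge-1$,
$$\psi(x,y)=2s+\mathbb E\big[(1-e^{-xX})(1-e^{-yY})\big]\ge2s-O(xy).$$
This is a contradiction. ∎

The next proof uses a test function of a kind that is standard for walks in wedges [19].

**Proposition 7.** *If the critical step has finite variance, its correlation $r$ is at most $-1/\sqrt2$.*

**Proof.** Use linear coordinates in which the covariance is the identity. The quadrant becomes a wedge of angle $\arccos(-r)$. Suppose this angle exceeds $\pi/4$.

Measure the polar angle $\vartheta$ from the bisector, and set $V=|p|^4(\cos k\vartheta+\delta)$. For $k<4$ close to 4 and $\delta$ small, $V$ is positive in a strictly smaller wedge and changes sign across its sides. In this smaller wedge, $\nabla^2V\ge k^2\delta|p|^2$. Fix a large $V_0$, and let $\mathcal W$ be the part of it where $V>V_0$. Let $V_N$ be the product of $V-V_0$ by a smooth non-negative cutoff in $p/N$, equal to 1 for $|p|\le N$ and to 0 for $|p|\ge2N$.

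Take $t=1$ and expand (2). Each term is a monomial times a product of terms of $F$. Mark one of these factors, with exponent $p$ off the axes, and sum over everything else. The result is $F_p$ times the law of $p+\sigma$, where $\sigma=(X,Y)$. The exponents of the unmarked factors are at most $\sigma+(2,2)$. So, for a small fixed $\epsilon$, at most one factor of a given term has $p$ large and $|\sigma|\le\epsilon|p|$. Summing (2) against $V_N\mathbf 1_{\mathcal W}$ therefore gives
$$\sum_{p\in\mathcal W}F_pV_N(p)\ \ge\ \sum_{p\in\mathcal W}F_p\,\mathbb E\big[V_N(p+\sigma);\,|\sigma|\le\epsilon|p|\big].$$

The expectation equals $V_N(p)+\frac12\nabla^2V_N(p)+o(|p|^2)$, uniformly in $N$ and $V_0$. If $V_0$ is large, we obtain
$$\sum_{p\in\mathcal W,\ |p|\le N}F_p|p|^2\ \lesssim\sum_{p\in\mathcal W,\ |p|>N}F_p|p|^2.$$
The right side tends to 0, because $z$ inherits a finite second moment from $S$. The left side is positive and increasing, which is absurd. ∎

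It remains to prove (i) when $c_1c_2>0$. We rescale $x$ and $y$ so that $C=(x+y)^3$.

## 5. From two variables to one: gluing along the kernel curve

In Sections 5 to 7, $t$ is close to 1, and either $|t|<1$ or $t=1$. When $|t|<1$, the series $F$ is holomorphic near the closed unit bidisc, by Proposition 1(a). The symbol $o(1)$ refers to the limit in which $t\to1$ and the point under study tends to the critical point.

### 5.1. Two folds

Treat $t$ and $f$ as parameters. Let $\mathcal M$ be the hypersurface $\Phi=0$ in the space of $(x,A,y,B)$, near the critical point. Put
$$\mathfrak p=-\Phi_x/\Phi_A,\qquad \mathfrak q=-\Phi_y/\Phi_B,\qquad \partial_1=\partial_x+\mathfrak p\,\partial_A,\qquad \partial_2=\partial_y+\mathfrak q\,\partial_B,$$
$$w=\Phi_{xy}+\mathfrak p\Phi_{Ay}+\mathfrak q\Phi_{xB}+\mathfrak p\mathfrak q\Phi_{AB}.$$
Both vector fields are tangent to $\mathcal M$, and $\partial_2\mathfrak p=-w/\Phi_A$, $\partial_1\mathfrak q=-w/\Phi_B$. Along the solution,
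$$D_x=\Phi_A(A'-\mathfrak p),\qquad D_y=\Phi_B(B'-\mathfrak q),\qquad D_{xy}=w+O(|D_x|+|D_y|).$$
Hence $w=0$ and $\partial_1w=\partial_2w=6$ at the critical point.

The *fold* is the surface $w=0$ of $\mathcal M$. Both $(x,A)$ and $(y,B)$ are coordinates on it. It has an equation
$$l:=x+g(y,B)=0.$$
On $\mathcal M$ we have $w=(6+o(1))\,l$ and $\partial_2g=1+o(1)$.

Let $\mathfrak p_*(x,A)$ and $\mathfrak q_*(y,B)$ be the restrictions of $\mathfrak p$ and $\mathfrak q$ to the fold. Writing $\Phi_A^0,\Phi_B^0$ for the critical values, define
$$\alpha(x)=\tfrac13\Phi_A^0\big(\mathfrak p_*(x,A(x))-A'(x)\big),\qquad \beta(y)=\tfrac13\Phi_B^0\big(\mathfrak q_*(y,B(y))-B'(y)\big).$$

Let $\Gamma$ be the curve $K=0$. By (5), $D=D_x=D_y=0$ on $\Gamma$. So $\Gamma$ lifts to $\mathcal M$, with $A'=\mathfrak p$ and $B'=\mathfrak q$. Integrating $\partial_2\mathfrak p$ and $\partial_1\mathfrak q$ from the fold gives
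$$\alpha(x)=l^2J_1,\qquad \beta(y)=l^2J_2\qquad\text{on }\Gamma, \tag{7}$$
where $J_1,J_2$ are holomorphic on $\mathcal M$ and have critical value 1.

### 5.2. The seam

Let $|v|=1$ and $(t,v)\ne(1,1)$. Then $\Re(1-S)>0$ on $|u|=1$. So $K(\cdot,v)$ has exactly one zero $U(v)$ in the closed disc, and this zero is simple and interior. If $t=v=1$, the only zero is $u=1$, because $uS$ is then a probability generating function of mean 1. The same statements hold with $u$ and $v$ exchanged.

Near the critical point, these zeros form an arc $y=-i\tau$, $x=\chi_t(\tau)$, with $\tau$ real. We call it the *seam*. The function $\chi_t(\tau)$ is continuous in $(t,\tau)$. So is its derivative $iS_y/S_x$, away from $(1,0)$.

**Lemma 8.** *We have $\chi_t'=i+o(1)$. For $t\ne1$, the function $l$ does not vanish on the seam, and it is positive at $\tau=0$ if $t$ is real. For $t=1$, we have $|\tau|^{4/3}\lesssim|l|=o(\tau)$ on the seam.*

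**Proof.** Let $t\ne1$. Since $\zeta$ and its derivative in the direction $(\chi_t',-i)$ vanish, so does the third derivative of $D=\zeta^2$ in this direction. The third derivatives of $D$ tend to those of $(x+y)^3$. This gives the first claim, which extends to $t=1$ by continuity.

The root being simple, we get $\zeta_y\sim\zeta_x\ne0$. The second claim follows from $w=D_{xy}=2\zeta_x\zeta_y$. We also see that $D_{xx}=2\zeta_x^2=O(l)$.

At $t=1$, we have $l=x+y+O(y^2)$. So $l=o(\tau)$ and $\Re x\lesssim|l|+\tau^2$ on the seam. Moving $x$ horizontally to the imaginary axis, we reach a point where $D=O((|l|+\tau^2)^3)$. At this point $|1-S|\gtrsim\tau^2$, since the steps generate $\mathbb Z^2$. Hence $\tau^4\lesssim(|l|+\tau^2)^3$. ∎

### 5.3. The common coordinate

We use the measurable Riemann mapping theorem in the following form ([1], [2, Ch. 5]). Let $\nu$ be supported in a fixed disc, with $|\nu|\le k<1$.

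- The equation $(\bar\partial-\nu\partial)\xi=0$ has a unique homeomorphic solution $\xi(\omega)=\omega+O(1/\omega)$. It is locally Hölder with exponent $(1-k)/(1+k)$, and so is its inverse.
- Every local solution of class $W^{1,2}$ is a holomorphic function of $\xi$.
- For a bounded right side supported in the disc, the inhomogeneous equation has a unique continuous solution, locally of class $W^{1,2}$, that vanishes at infinity.
- These solutions converge locally uniformly when the data converge boundedly almost everywhere.

Take a small square centred at 0 in the plane of $\omega=\sigma+i\tau$. On its right half, put $x=\chi_t(\tau)+\sigma$. On its left half, put $y=-\omega$. The two halves meet along the seam.

**Proposition 9.** *There is a coordinate $\xi$ on the square, depending continuously on $t$, in which $x$ is holomorphic on the right half and $y$ on the left half, and*
$$\alpha=(\mu-\xi^2)\,e_+,\qquad\beta=(\mu-\xi^2)\,e_-.$$
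*Here $\mu(t)\to0$, and $e_\pm=\lambda^2+o(1)$ for a constant $\lambda>0$.*

**Proof.** Take $\nu=(1+i\chi_t')/(1-i\chi_t')$ on the right half, and $\nu=0$ elsewhere. By Lemma 8, $|\nu|$ is as small as we wish. This defines $\xi$.

Let $\phi(\tau)$ be the value of $\log(J_2/J_1)$ on the seam. Let $\Xi$ equal $\alpha e^{\phi}$ on the right half and $\beta$ on the left half. By (7), $\Xi$ is Lipschitz. Let $s$ solve the inhomogeneous equation whose right side is $(\bar\partial-\nu\partial)\phi$ on the right half and 0 elsewhere. Then $\Xi e^{-s}$ is a holomorphic function of $\xi$.

At $t=1$, its modulus on the seam lies between multiples of $|\tau|^{8/3}$ and $\tau^2$. The Hölder exponents being close to 1, its zero at the centre has order exactly 2. Shrink the square so that there is no other zero. For $t$ close to 1 there are then two zeros, and we translate $\xi$ so that they are opposite. This gives the factorization, with $e_\pm\to e_0\ne0$. For real $t$ the construction commutes with conjugation, so $e_0$ is real.

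Suppose that $e_0<0$, and take $t=1$. On the seam, $l\sqrt{J_1}=\pm\xi\sqrt{-e_+}$. By conjugation, the sign is the same for $\tau>0$ and $\tau<0$. Now $(x,A,l\sqrt{J_1})$ are coordinates on $\mathcal M$. So this formula extends $y$ to the right half, and $y$ is holomorphic at $\xi=0$. Then $y=O(\xi)=O(l)$ on the seam, which contradicts Lemma 8. ∎

Write $\mu=\eta^2$. We call $t\ne1$ *good* if

- $|\arg\eta|<\pi/3$, with $\eta$ in the right half and $-\eta$ in the left half;
- the seam avoids the two horizontal slits $\pm(\eta+\mathbb R_+)$.

Real values of $t$ are good. Indeed, the seam then has a single real point, and $l^2>0$ forces this point to lie between two real zeros. We prove in Section 7 that every $t$ close to 1 is good. Until then, $t$ is assumed to be good or equal to 1.

Let $m=\sqrt{\mu-\xi^2}$ off the slits, with $m(0)=\eta$. At $t=1$ we take its limit. In the right half, the coordinates $(x,A(x),m\sqrt{e_+})$ define a point of $\mathcal M$. In the left half, so do $(y,B(y),m\sqrt{e_-})$. Both give the lift of $\Gamma$ on the seam. The sign is correct for real $t$ by Lemma 8, hence for $t=1$, and hence for good $t$ by continuity at a fixed $\tau\neq0$.

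We have thus extended $\Gamma$ to a holomorphic map from the doubly slit domain to $\mathcal M$. On it, $dA=\mathfrak p\,dx$, $dB=\mathfrak q\,dy$, and
$$x+g(y,B)=l=(\lambda+o(1))\sqrt{\mu-\xi^2}. \tag{8}$$
The functions $x,A$ are holomorphic across the right slit, and $y,B$ across the left one.

### 5.4. The origin of the logarithm

Set $M=|\xi|+|\eta|$ and $L=\log(1/M)$. For a small radius $r_0$, define
$$\mathcal Z_\pm=\{|\xi|<r_0,\ \pm\Re\xi>-M/5\},\qquad\mathcal Z=\mathcal Z_+\cap\mathcal Z_-.$$
The region $\mathcal Z_+$ is at distance $\gtrsim M$ from the left slit, and $|l|\asymp M$ on $\mathcal Z$. We shall decrease $r_0$ and the constant $1/5$ finitely many times without comment.

For $j$ holomorphic on $\mathcal Z$, let $\mathcal C_\pm j$ be the continuation to $\mathcal Z_\pm$, from the half-plane $\pm\Re\xi>0$, of
$$\frac1{2\pi}\int_{-r_0}^{r_0}\frac{j(i\tau)\,d\tau}{\xi-i\tau}.$$
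From here on, $\tau$ parametrizes the imaginary $\xi$-axis. We have $\mathcal C_+j-\mathcal C_-j=j$. By Cauchy's formula, any pair of functions on $\mathcal Z_\pm$ with difference $j$ equals $\mathcal C_\pm j+\Theta$. Here $\Theta$ is the Cauchy integral of their values on the two halves of the circle $|\xi|=r_0$.

Suppose that $|j|\le J(M)$, where $J$ varies by a bounded factor when $M$ does. Pushing the contour away from $\xi$ gives
$$|\partial_\xi^k\,\mathcal C_\pm j|\lesssim\int_0^{r_0}\frac{J(|\eta|+\tau)}{(M+\tau)^{k+1}}\,d\tau. \tag{9}$$

**Lemma 10.** *We have $dx/d\xi\sim\lambda L/\pi$ on $\mathcal Z_+$, and $dy/d\xi\sim-\lambda L/\pi$ on $\mathcal Z_-$.*

**Proof.** By (8), the pair $(x,-g)$ equals $\mathcal C_\pm l+\Theta$, with $\Theta$ bounded. Differentiate in $\xi$. The range $|\tau|\lesssim M$ contributes $O(1)$. The rest contributes
$$\frac1{2\pi}\int_{M<|\tau|<r_0}\frac{(\lambda+o(1))|\tau|}{\tau^2}\,d\tau+O(1)\sim\frac{\lambda L}\pi.$$
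Finally, $dg/dy\to1$. ∎

This lemma has three consequences.

1. Near the centre, the seam is almost vertical in the $\xi$-plane.
2. At $t=1$, we have $x\sim\lambda\xi L/\pi$. So $x(\mathcal Z_+)$ contains a punctured neighbourhood of 0 in the closed right half-plane, and so does $y(\mathcal Z_-)$.
3. To the left of the seam, (7) gives $x$ and $A$ as holomorphic functions of $(t,y)$, and $dx/dy\ne0$ in $\mathcal Z_+$. So the continuation of $A$ is holomorphic in $(t,x)$, and every $A^{(k)}$ is holomorphic on $\mathcal Z_+$. The same holds for $B^{(k)}$ on $\mathcal Z_-$. The identities $D=D_x=D_y=0$ persist along the continued curves.

## 6. The linearized equation

Let $G=c+ua+vb+uvZ$ be a scalar multiple of a $t$-derivative of $F$, and put $h=G-\mathcal LG$. By (4),
$$K_Aa+K_Bb+K_fc=h\quad\text{on }\Gamma. \tag{10}$$
Near the critical point, this reads $\Phi_Aa+\Phi_Bb=-c\,\Phi_f+h$. This formula continues $h$ to $\mathcal Z$.

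### 6.1. Local solutions

Let $\varphi$ be a linear combination of $\Phi_f$ and $\Phi_t$. There are holomorphic functions $a_\varphi(x,A)$ and $b_\varphi(y,B)$, linear in $\varphi$, such that
$$\Phi_Aa_\varphi+\Phi_Bb_\varphi=\varphi+O(l^2)\quad\text{on }\mathcal M. \tag{11}$$
Indeed, $\partial_1$ is transverse to the fold and kills $b_\varphi$. We require $\partial_1(a_\varphi\Phi_A/\Phi_B)=\partial_1(\varphi/\Phi_B)$ on the fold. This is a linear differential equation along $\partial_x+\mathfrak p_*\partial_A$, which we solve with zero data at $x=0$. Then (11), restricted to the fold, defines $b_\varphi$.

Non-zero data give in the same way a non-vanishing solution $(a^\circ,b^\circ)$ for $\varphi=0$. We normalize it by $\Phi_Aa^\circ=1$ at the critical point. Put
$$n_\pm=\mathcal C_\pm\log\Big(-\frac{\Phi_Bb^\circ}{\Phi_Aa^\circ}\Big).$$
The logarithm is $O(M^2)$, and $\Phi_Aa^\circ e^{n_+}+\Phi_Bb^\circ e^{n_-}=0$ on $\mathcal Z$. Hence every solution of $\Phi_Aa+\Phi_Bb=\varphi+h$ can be written
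$$a=a_\varphi+a^\circ\mathcal B_+,\qquad b=b_\varphi+b^\circ\mathcal B_-,\qquad \mathcal B_\pm=e^{n_\pm}(\mathcal C_\pm j+\Theta), \tag{12}$$
where $\Theta$ is holomorphic in the disc and
$$j=\frac{h+\varphi-\Phi_Aa_\varphi-\Phi_Bb_\varphi}{\Phi_Aa^\circ e^{n_+}}.$$
If $h=0$, and $\varphi,\Theta$ are bounded, then $j=O(M^2)$. In that case (9) gives
$$\mathcal B_\pm=O(1),\qquad \partial_\xi\mathcal B_\pm=O(1),\qquad\partial_\xi^2\mathcal B_\pm=O(L),\qquad \mathcal B_+-\mathcal B_-=O(M^2). \tag{13}$$

### 6.2. Global solutions

**Lemma 11.** *Let $t=1$. Let $a,b$ be holomorphic in the unit disc and continuous on its closure minus 1. Assume that $(a,b,c)$ satisfies (10) with $h=0$ at the points of $\Gamma\setminus\{(1,1)\}$ where $|u|=1$ or $|v|=1$. Assume also that it has the form (12) with $h=0$ and $\varphi=-c\Phi_f$. Then $a=b=c=0$.*

**Proof.** On the torus, define $Z=-(K_Aa+K_Bb+K_fc)/K$. The coefficients $K_A,K_B,K_f$ are Lipschitz, since $z,A,B$ have finite first moments. By (13), $a$ and $b$ are within $O(|x|)$ and $O(|y|)$ of their limits at 1. The numerator vanishes along the seam, so it is $O(|x|+|y|)$. Since $|K|\gtrsim|x|^2+|y|^2$, the function $Z$ is integrable.

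For fixed $v\ne1$, the only zero of $K$ in the $u$-disc is cancelled by the numerator. The same holds with $u$ and $v$ exchanged. So the Fourier coefficients of $Z$ are supported in $\mathbb N^2$.

Hence $G=c+ua+vb+uvZ$ is a power series with $G=\mathcal LG$, and its coefficients tend to 0. Each $G_p$ is a combination of the $G_{p-\sigma}$, over the steps $\sigma$, with non-negative weights of total at most 1. If $G\neq0$, the finite set where $|G_p|$ is maximal must therefore be stable under subtraction of every step. This is impossible. ∎

Let $\Omega$ be the closed unit bidisc, deprived of the lines $u=1$ and $v=1$. Let $t\to1$ along a sequence of good values. We say that $h$ *has size* $\theta$ if $\int_{-r_0}^{r_0}|h(i\tau)|\,d\tau=O(\theta)$, and $h=O(\theta)$ *away from the critical point*. The latter means on each compact subset of $\Omega$, and on each set $\mathcal Z\cap\{|\xi|\ge\delta\}$.

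**Proposition 12.**

(a) *If $h$ has size $\theta$, then $c,a,b,Z$ are $O(\theta)$ on compact subsets of $\Omega$. Moreover $\Theta=O(\theta)$ in (12), taken with $\varphi=-c\Phi_f$.*

(b) *Suppose that $h$ has size 1, tends to 0 away from the critical point, and satisfies $\int_{-r_0}^{r_0} h(i\tau)\,d\tau\to1$. Then $G$ converges locally uniformly in the open bidisc. The limit $G^*$ does not depend on the sequence, and $\Delta_u\Delta_vG^*\ne0$.*

**Proof.** Fix a small $\delta$. There is $\delta'>0$ with the following property, and its symmetric counterpart. If $|v-1|\ge\delta$ and $1-\delta'\le|v|\le1$, then $K(\cdot,v)$ has a zero with $|u|\le1-\delta'$, at which $|K_B|\gtrsim1$.

Let $N$ be the maximum of $|c|$ and of $|a|,|b|$ on the disc of radius $1-\delta'$. By (10), $a$ and $b$ are $O(N+\theta)$ at distance at least $\delta$ from 1. This bounds them on the two halves of the circle $|\xi|=r_0$; between the seam and the imaginary axis, we use (10) once more. So $\Theta=O(N+\theta)$. Now (12), with the second consequence of Lemma 10, extends the bound to every compact subset of the closed disc minus 1.

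The same bound follows for $KZ$, by (4), and then for $Z$. Indeed, at $t=1$, each zero of $K$ in $\Omega$ is the centre of a small analytic disc of $\Omega$ on whose boundary $K\ne0$. We apply the maximum principle on this disc and its neighbours.

If $N/\theta$ were unbounded, we could normalize $N=1$ and extract a convergent subsequence with $\theta\to0$. Its limit would be non-zero and, by (10) and (12), would satisfy the hypotheses of Lemma 11. This proves (a).

In case (b), every subsequential limit satisfies these hypotheses, except that $\mathcal C_\pm j$ contains an extra term $c_*/\xi$. The constant $c_*\ne0$ does not depend on the sequence. By Lemma 11, two such limits coincide. Finally, the limit of $a$ is unbounded near $u=1$. If the limit of $Z$ were zero, we would have $K_Aa+K_Bb+K_fc=0$ identically. This is impossible at $v=0$, $u\to1$, where $K_A\neq0$. ∎

## 7. From the first derivative to the fourth

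Put $L_0=\log(1/|\eta|)$ and $R=M/|\eta|$. Let $D_{i,k}$ be the value of $\partial_x^i\partial_t^kD$ at the point of $\Gamma$ with coordinate $\xi\in\mathcal Z$.

By Lemma 10 and Cauchy's inequalities, each derivative in $x$ multiplies our bounds by $1/(ML)$. Since $\alpha=O(M^2)$, the functions $\alpha,\alpha',\alpha''$ tend to 0. From the definition of $\alpha$, the first three $x$-derivatives of $A$ then tend to their critical values, and
$$\partial_x^iA=O(M^{3-i}/L)\qquad(i\ge4). \tag{14}$$
Differentiating $D_x=0$ along $\Gamma$ gives $D_{xx}\sim D_{xy}$. Thus
$$D_{2,0}\sim6l,\qquad D_{3,0}\to6. \tag{15}$$

### 7.1. The first derivative

**Lemma 13.** *There is $\kappa>0$ such that $D_{1,1}\sim\kappa/L$. Moreover $\dot f,\dot A,\dot B$ and $\partial_x\dot A$ are bounded on $\mathcal Z$, and $\partial_x^i\dot A=O(M^{1-i}/L^2)$ for $i\ge2$.*

**Proof.** For $G=\dot F$, the function $h$ is $H_t$. It equals $-\Phi_t$ on $\mathcal Z$, so it has size 1. By Proposition 12 and positivity, $\dot f,\dot A,\dot B$ converge inside the unit disc as $t\to1$.

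Now use (12) with $\varphi=-\Phi_t-\dot f\Phi_f$ and $h=0$. Then (13) holds, and gives the stated bounds. It also shows that the functions $\partial_\xi\mathcal B_\pm$ are equicontinuous, and have a common limit $\kappa_0$ as $(t,\xi)\to(1,0)$.

By (11) and (12),
$$\dot D=\Phi_Aa^\circ\big(\mathcal B_+(x)-\mathcal B_-(y)\big)+I_1+I_2\,\mathcal B_-(y), \tag{16}$$
where $I_1,I_2$ are holomorphic functions of $(x,A,y,B)$ in the ideal generated by $l^2$ and $\Phi$. Differentiating in $x$ at a point of $\Gamma$ gives $D_{1,1}=(\pi\kappa_0/\lambda+o(1))/L$.

It remains to prove that $\kappa_0>0$. Take $t=1$ and $x=y>0$ small. These values correspond to real points $\xi_+>0>\xi_-$. By (13) and (16),
$$\dot D=(1+o(1))\,\kappa_0(\xi_+-\xi_-)+O(x^2).$$
On the other hand, $\dot D=2\zeta\dot\zeta$ with $\zeta\asymp x^{3/2}$. Since $\dot S\ge S$ and $\dot A,\dot B,\dot f$ are bounded, we have $\dot\zeta\gtrsim1$. So $\dot D\gtrsim x^{3/2}$, which forces $\kappa_0>0$. ∎

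**Proposition 14.** *Every $t$ close to 1 in the open unit disc is good. For some $c>0$,*
$$\mu\sim c\,\frac{1-t}{\log(1/|1-t|)}.$$

**Proof.** By (8), $l^2$ has a unique critical point in $|\xi|<|\eta|/2$. The corresponding value $\Lambda(t)$ is locally holomorphic in $t$, and $\Lambda\sim\lambda^2\mu$. We may compute its derivative at fixed $y$. Along the curves, $\partial_tx=-D_{1,1}/D_{2,0}$, so that
$$\dot\Lambda=2l\Big(-\frac{D_{1,1}}{D_{2,0}}+O(1)\Big)\sim-\frac\kappa{3L_0},\qquad \frac d{dt}\Big(\Lambda\log\frac1\Lambda\Big)\to-\frac{2\kappa}3.$$
Join 1 to $t$ by a real segment, followed by an arc centred at 1. As long as the points of this path are good, integration gives $\Lambda\log(1/\Lambda)\sim2\kappa(1-t)/3$. This is the announced estimate. It implies $|\arg\eta|\le\pi/4+o(1)$.

Goodness is an open condition. Consider a first point of the arc where it might fail. At this point, by continuity:

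- $|\arg\eta|<\pi/3$;
- a fixed central part of the seam is a graph of slope at most 1 over the imaginary axis;
- the rest of the seam is close to its position at $t=1$, and so stays away from the real axis.

By Lemma 8, the zeros $\pm\eta$ cannot reach the seam, so they remain in their respective halves. The horizontal slits therefore miss the seam, and the point is good. ∎

### 7.2. Higher derivatives

Write $\tilde O(\cdot)$ for a bound that holds up to a power of $1+\log R$. Since $L_0=L+\log R$, we have $1/L=\tilde O(1/L_0)$, and $ML_0^n=\tilde O(1)$ for every $n$. Define
$$h_k=F^{(k)}-\mathcal LF^{(k)},\qquad [G]_{i,k}=M^{i+2k}L_0^k\,\partial_x^i\partial_t^kG,\qquad d_{i,k}=M^{-3}[D]_{i,k}.$$
We call $i+2k$ the *weight*. On the bidisc, $h_k$ is a polynomial with bounded coefficients in the $t$-derivatives of $z,A,B,f$ of order less than $k$. Each of its monomials has total order at most $k$.

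For fixed $y$, the critical value of $x\mapsto D$ vanishes for all $t$. We differentiate this identity $k$ times. The result expresses $d_{0,k}$ as a universal polynomial in $1/d_{2,0}$ and the $d_{i,k'}$ with $i\ge1$, $k'<k$. In each monomial, the indices $k'$ add up to $k$. By (15) and Lemma 13,
$$d_{1,0}=0,\qquad|d_{2,0}|\asymp1,\qquad d_{3,0}=O(1),\qquad d_{1,1}=\tilde O(1).$$

**Lemma 15.** *Let $i\ge1$ and $i+2k\ge4$. On $\mathcal Z$, we have $d_{i,k}=\tilde O(1/L_0)$ for $k\le2$, and $d_{i,3}=\tilde O(R^2/L_0)$. Moreover*
$$M^5L_0^4\,h_4=d_{0,4}+\tilde O(R^2/L_0)=\tilde O(R^2), \tag{17}$$
*and $h_4=O(|\eta|^{-2})$ on compact subsets of $\Omega$.*

**Proof.** By the chain rule, for weight at least 4,
$$[D]_{i,k}=\Phi_A[A]_{i,k}+\Phi_B[B]_{i,k}+\Phi_f[f]_{i,k}+\text{products}. \tag{18}$$
Each product has at least two factors, which are normalized derivatives of $x,t,A,B,f$. For $i=0$, the three linear terms add up to $M^{2k}L_0^kh_k$. For $i\geq1$, only the first one is present.

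A factor of weight $n\le3$ is $O(M^nL_0)$. We prove by induction on the order in $t$ that a factor of larger weight is $\tilde O(M^3)$ if this order is at most 2, and $\tilde O(M^3R^2)$ if it is 3. It follows at each stage that the products in (18) are $\tilde O(M^3/L_0)$, with one extra factor $R^2$ when a third $t$-derivative occurs.

*Orders 0 and 1.* By (14) and Lemma 13, $[A]_{i,k}=\tilde O(M^3/L_0)$ for weight at least 4.

*Order 2.* We now have $d_{0,2}=\tilde O(1)$, so that $h_2=\tilde O(M^{-1}L_0^{-2})$. Thus $h_2$ has size $L_0^n$ for some $n$. By Proposition 12(a), (12) and (9), the functions $\ddot A,\ddot B,\ddot f$ are $\tilde O(M^{-1}L_0^{-2})$. Their normalized values are $\tilde O(M^3)$. Each $x$-derivative gains a factor $1/L$, so $[A]_{i,2}=\tilde O(M^3/L_0)$ for $i\geq1$.

*Order 3.* In the same way $h_3=\tilde O(M^{-3}L_0^{-3})$, and $h_3$ has size $|\eta|^{-2}L_0^{-3}$. So the third derivatives of $A,B,f$ are $O(M^{-1}|\eta|^{-2}L_0^{-3})$. Their normalized values are $O(M^3R^2)$, and $[A]_{i,3}=\tilde O(M^3R^2/L_0)$ for $i\geq1$.

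*Order 4.* Each monomial of $d_{0,4}$, and each product in (18), contains at most one third $t$-derivative. This gives (17). The bound on $\Omega$ follows from the sizes of $h_1,h_2,h_3$ and Proposition 12(a). ∎

Now let $t\to1$ with $R$ bounded. By Lemma 15, only $d_{2,0}$, $d_{3,0}$ and $d_{1,1}$ contribute to the limit of $d_{0,4}$. Put $\ell=l/M$. We may therefore compute with the polynomial
$$\mathsf x^3+3\ell\,\mathsf x^2+\kappa\,\mathsf t\,\mathsf x.$$
Its critical value in $\mathsf x$ near 0 is $-2(\ell^2-\kappa\mathsf t/3)^{3/2}$, plus an affine function of $\mathsf t$. The number $d_{0,4}$ must cancel the fourth derivative of this value. Hence $d_{0,4}\sim\kappa^4/(72\ell^5)$, that is,
$$h_4\sim\frac{\kappa^4}{72\,\lambda^5L_0^4}\,(\mu-\xi^2)^{-5/2}.$$

By (17), $h_4=\tilde O(|\eta|^{-5}L_0^{-4}R^{-3})$ throughout $\mathcal Z$. So dominated convergence applies after the substitution $\tau=|\eta|s$. Since $\int_{\mathbb R}(\mu+\tau^2)^{-5/2}d\tau=4/(3\mu^2)$, Proposition 14 gives
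$$I(t):=\int_{-r_0}^{r_0}h_4(i\tau)\,d\tau\ \sim\ \frac{\kappa^4}{54\,\lambda^5L_0^4\,\mu^2}\ \sim\ \frac{c}{(1-t)^2\log^2(1-t)}, \tag{19}$$
for some $c>0$.

### 7.3. End of the proof of Theorem 2

By Lemma 15 and (19), the function $G=F^{(4)}/I(t)$ satisfies the hypotheses of Proposition 12(b). So there are constants $c_p$ such that
$$F_p^{(4)}(t)=\frac{c_p+o(1)}{(1-t)^2\log^2(1-t)}\qquad(t\to1,\ |t|<1). \tag{20}$$
Moreover $c_p\ne0$ for some $p$ with positive coordinates.

Let $W(t)=t^2(1-t)^{-2}\log^{-2}(1-t)$. Its $n$th coefficient is asymptotic to $n/\log^2n$ [17, Thm. VI.2]. The integral of $|W|$ on the circle $|t|=1-1/n$ is $O(n/\log^2n)$. By (20) and Proposition 1(c), the difference $F_p^{(4)}-c_pW$ is $o(W)$ near 1 and bounded elsewhere. Cauchy's formula on that circle gives
$$[t^n]F_p=\frac{c_p+o(1)}{n^3\log^2n}.$$
The $c_p$ are therefore non-negative, and by (3) they are all positive.

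Along a ray ending at a singularity, a D-finite function is a linear combination of functions with expansions
$$e^{P(\epsilon^{-1/k})}\,\epsilon^{a}\sum_{n\ge0}P_n(\log\epsilon)\,\epsilon^{n/k}.$$
Here $\epsilon$ is the distance to the singularity, $P$ is a polynomial, and the $P_n$ are polynomials of bounded degree [16, Thm. 2]. No negative power of a logarithm can occur in the leading term. So (20) shows that $F_p$ is not D-finite. Extracting a coefficient preserves D-finiteness, so $F$ is not D-finite either.

Together with Propositions 6 and 7, this proves the theorem. ∎

## 8. The exception cannot be removed

**Proposition 16.** *There are admissible equations for which $\sum_nn^3\rho^n\,[t^n]F_{0,0}$ converges. They fall under case (ii) of Theorem 2.*

**Proof.** Take a centred law charging all eight small steps. Choose its correlation so close to $-1$ that the wedge in the proof of Proposition 7 has angle less than $\pi/21$. Let $T(u,v)$ be its generating function, and $\mathcal T$ the transition operator of the walk killed outside $\mathbb N^2$. The equation
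$$F=t(1+\mathcal TF+\epsilon F^2)$$
has the form (2) and is admissible. Here $S=tT+2\epsilon tF$, and $\rho\le1$.

Write $\langle p\rangle=1+i+j$. For $14\le a\le20$, the function $|p|^{-a}\cos21\vartheta$ is positive and strictly superharmonic in the closed wedge. Translate its pole far to the south-west. We obtain $V_a\asymp\langle p\rangle^{-a}$ such that, under the chosen law,
$$\mathbb E\,V_a(p-\sigma)\le(1-\delta\langle p\rangle^{-2})\,V_a(p)\qquad(p\in\mathbb N^2).$$

For $t<\rho$, rescale $u,v$ so that $S(t,\cdot)$ is minimal at $(1,1)$. There $S<1$ and the gradient of $S$ vanishes. By Proposition 1(a), the coefficients of $F$ and of its $t$-derivatives decay exponentially. Put $\|F\|=\max_pF_p/V_{20}(p)$. This quantity is continuous in $t$ and tends to 0 with $t$.

Let $\mathcal L'$ be obtained from $\mathcal L$ as follows: when computing the coefficient at $(i,j)$, keep only the monomials of $2\epsilon tF$ of degree at most $(i+j)/2$ in $(u,v)$. Then $F\le t+\mathcal L'F$.

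Suppose that $\|F\|\le2N$. The rescaling factors are then $1+O(\epsilon N)$. Expand $V_a$ about $p$. The constant term has weight at most $\min(1,2t)$. The first-order terms cancel, apart from a tail. This tail, and the changes in the second-order terms, are $O(t\epsilon N\langle p\rangle^{-2}V_a)$. Also $(\mathcal L-\mathcal L')V_a=O(\epsilon N\langle p\rangle^{-20})$. So for $\epsilon N$ small, and with $\delta'$ independent of $N$,
$$\mathcal L'V_{20}\le(1-\delta'\langle p\rangle^{-2})V_{20},\qquad \mathcal LV_a\le(1-\delta'\langle p\rangle^{-2})V_a\quad(a\le18).$$

Evaluate $F\le t+\mathcal L'F$ at a point where $F_p/V_{20}(p)$ is maximal. This point must be the origin, and $\|F\|\le1/(\delta'V_{20}(0))$. We choose this number as $N$, and then take $\epsilon$ small. By continuity, $\|F\|\le N$ for all $t<\rho$.

Finally, $(1-\mathcal L)F^{(k)}$ is a sum of shifts and products of lower derivatives. The same maximum principle gives $F_p^{(k)}=O(V_{20-2k}(p))$ for $k=1,2,3$, uniformly in $t<\rho$. Taking $k=3$ and $p=(0,0)$ proves the proposition. ∎

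## 9. Final remarks and questions

Theorem 2 shows that the algebraicity theorem of [7] fails systematically once a second, independent catalytic variable is present. Universality survives, although it does not hold for the corresponding linear equations. Three problems are left open.

**1.** We have not determined the asymptotic behaviour in case (ii). When the correlation $r$ is strictly less than $-1/\sqrt2$, we expect the factor $n^{-1-\pi/\arccos(-r)}$ of quadrant excursions. We do not know whether an admissible equation of this type can have an algebraic solution.

**2.** Equation (2) has order one in each variable. This gives the kernel a single root in the disc, and the proof relies on it. Does the same law hold at higher order, and for irreducible systems?

**3.** What happens with three or more catalytic variables? The kernel then vanishes on a hypersurface of dimension at least two, and the gluing of Section 5 has no evident analogue.
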